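# Equivariant spectral asymptotics of Toeplitz operators at singular values of the moment map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guillemin, Uribe and Wang expanded the spectral measure of a torus-invariant Toeplitz operator on the weight spaces $k\alpha$, assuming that $\alpha$ is a regular value of the moment map and that the action on the level set is free. We remove both assumptions, allow any compact connected Lie group, and obtain a complete expansion that is uniform over all weights. It contains no logarithms and no fractional powers. For tori we compute the leading term on the singular reduced space. As applications, we remove the logarithmic loss from the equivariant Weyl law for singular actions, and we prove Richardson's conjecture that the equivariant heat trace has no logarithmic terms.

## 1. Results

### Setting

Let $X$ be a closed manifold with a smooth positive density, and let $\Sigma\subset T^*X\setminus0$ be a closed symplectic cone of dimension $2n$. Let $\Pi$ be a Toeplitz projector for $\Sigma$ in the sense of [BG] and [GUW, §2], with range $\mathcal H\subset L^2(X)$. Examples are Szegő projectors, and $\Pi=I$ with $\Sigma=T^*X\setminus 0$.

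A compact connected Lie group $G$ acts on $X$, preserving the density and commuting with $\Pi$. Its moment map $\Phi:\Sigma\to\mathfrak g^*$ is given by the symbols of the self-adjoint generators of the action on $\mathcal H$. Let $T$ be a maximal torus, $\Lambda\subset\mathfrak t^*\subset\mathfrak g^*$ its weight lattice, and $\Lambda_+$ the dominant weights. We write $\mathcal H_\lambda$ for the $T$-weight spaces and $M_\lambda=\operatorname{Hom}_G(V_\lambda,\mathcal H)$ for the multiplicity spaces.

As in [GUW], $P$ is an invariant self-adjoint classical pseudodifferential operator of order $d>0$ that commutes with $\Pi$ and has positive principal symbol $p$. Put $Q=P|_{\mathcal H}$ and $q=p|_\Sigma$.

A family $A_\hbar=\Pi B_\hbar\Pi$, $0<\hbar\le1$, is **admissible** if $B_\hbar$ is a semiclassical pseudodifferential operator of order $-\infty$ with full symbol $\sim\sum_{j\ge0}\hbar^jb_j$, where all $b_j$ are supported in one compact subset of $T^*X\setminus0$. Its principal symbol is $b_0|_\Sigma$. The main example is $f(\hbar^dQ)$ with $f\in C_c^\infty(0,\infty)$, whose principal symbol is $f\circ q$.

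### Previous results

Theorems 1.1 and 1.2 of [GUW] expand $\operatorname{Tr}(f(k^{-d}Q)|\mathcal H_{k\alpha})$ in powers of $k$ when $G=T$, $\alpha$ is a regular value, and $T$ acts freely on $\Phi^{-1}(\alpha)$. In the Kähler case, Charles [C] treats regular values with finite stabilizers. The results of [GU, MZ, Pa] on ladders and equivariant kernels also assume regularity or transversality.

At singular values, the best results I know are these.

- For compact prequantized manifolds, the multiplicities are quasi-polynomial along rays (Meinrenken–Sjamaar [MS]). This concerns dimensions, not spectra.
- Witten integrals have complete expansions for circle actions (Delarue–Ramacher [DR], Delarue–Ioos–Ramacher [DIR]).
- Galasso [Ga] expands the equivariant Szegő kernel within distance $O(k^{-1/2})$ of a singular point.
- For $\Pi=I$ and a fixed representation, the leading Weyl asymptotics are due to Donnelly [D] and Brüning–Heintze [BH1]. With $m=\dim X/G$, Ramacher [Ra] obtained the remainder $O(\tau^{(m-1)/d}(\log\tau)^L)$, where $L$ depends on the orbit types. Küster–Ramacher [KR] give a leading term with remainder for slowly growing weights.
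- Brüning–Heintze [BH2] expand the equivariant heat trace in terms $t^{(j-m)/2}(\log t)^l$. The logarithms were known to vanish in special cases, such as connected groups of rank one [BH2] and constant curvature [BS]. Richardson [Ri, §2] conjectured that they always vanish.

### New results

A **cell** in a lattice $\Gamma$ is the intersection of a closed rational polyhedron with a coset of $N\Gamma$, for some $N\geq1$. The polyhedron may be unbounded and of any dimension.

**Theorem 1 (uniform expansion).** There is a finite partition of $\Lambda_+$ into cells, depending only on $\Pi$ and the action, with the following property. For every $G$-invariant admissible $A_\hbar$ and every cell $C$, there are $c_j\in C_c^\infty(\mathfrak t^*)$ such that for every $J$,
$$\operatorname{Tr}(A_\hbar|M_\lambda)=\sum_{j<J}\hbar^{j-n}c_j(\hbar\lambda)+O(\hbar^{J-n}),$$
uniformly in $\lambda\in C$ and $0<\hbar\le1$.

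Consider a ladder $\lambda_k=k\alpha+\nu$, with $\alpha\in\Lambda_+$, $\nu\in\Lambda$, and $\lambda_k$ dominant for large $k$. We allow $\alpha=0$. For large $k$, the cell containing $\lambda_k$ depends only on $k$ modulo some integer $N$. Taylor expansion at $\alpha$ gives
$$\operatorname{Tr}(A_{1/k}|M_{\lambda_k})\sim\sum_{j\ge0}\beta_j(k)\,k^{n-j},\qquad \beta_j(k+N)=\beta_j(k).\tag{1}$$
If $\alpha=0$, the $\beta_j$ are constant. If $\alpha\neq0$, then (1) applies to $f(k^{-d}Q)$ for every $f\in C_c^\infty(\mathbb R)$. Indeed, the Casimir operator is bounded by a multiple of $(P+\mathrm{const})^{2/d}$, so $k^{-d}Q\ge c>0$ on $M_{\lambda_k}$ for large $k$.

For $G=T$, the reduced space $\Sigma_\alpha=\Phi^{-1}(\alpha)/T$ is stratified by orbit type into connected symplectic manifolds [SL]. Let $2m$ be their largest dimension, $\Sigma_\alpha^{\rm top}$ the union of the strata of that dimension, and $d\sigma$ its Liouville measure. Put $\epsilon_k([z])=1$ if the character $k\alpha$ is trivial on the stabilizer of $z$, and $\epsilon_k([z])=0$ otherwise.

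**Theorem 2 (singular reduction by a torus).** Let $G=T$, and let $\alpha\in\Lambda$ be any weight with $\Sigma_\alpha\ne\emptyset$. Choose $N\geq1$ such that $N\alpha$ is trivial on the stabilizer of every point of $\Phi^{-1}(\alpha)$; such an $N$ exists. If $A_\hbar$ is invariant and admissible with principal symbol $a$, then
$$\operatorname{Tr}(A_{1/k}|\mathcal H_{k\alpha})\sim\Big(\frac k{2\pi}\Big)^m\sum_{j\ge0}c_j(k)k^{-j},\qquad c_0(k)=\int_{\Sigma^{\rm top}_\alpha}\epsilon_k\,a\,d\sigma,$$
and all $c_j$ are $N$-periodic.

For a free action one takes $N=1$ and recovers Theorems 1.1 and 1.2 of [GUW]. Periodic coefficients are unavoidable in general. Let $T^2$ act on $S^9$ with weights $(1,0),(1,1),(1,1),(1,-1),(1,-1)$. Then $\alpha=(1,0)$ is a singular value and $\dim\mathcal H_{k\alpha}=\sum_{0\le j\le k/2}(j+1)^2$.

Return to general $G$. Let $\mu_k$ be the counting measure of the positive eigenvalues of $k^{-d}Q$ on $M_{\lambda_k}$. Call $E>0$ **noncritical** if the Hamilton field $H_q$ is not tangent to the $G$-orbit at any point of $\Phi^{-1}(\alpha)\cap q^{-1}(E)$.

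**Theorem 3 (sharp Weyl law on every ladder).** Let $m$ be any integer such that $\mu_k(f)=O(k^m)$ for all $f\in C_c^\infty(0,\infty)$. Let $\bar\mu_k$ be the positive measure, periodic in $k$, given by the coefficient of $k^m$ in (1). If $E_1<E_2$ are noncritical, then
$$\mu_k([E_1,E_2])=k^m\bar\mu_k([E_1,E_2])+O(k^{m-1}).$$

**Theorem 4 (no logarithms on orbit spaces).** Let any compact Lie group $G$, possibly disconnected, act on a connected closed manifold $X$, preserving a density. Put $m=\dim X/G$. Let $V$ be an irreducible representation and $M=\operatorname{Hom}_G(V,L^2(X))$. Let $P$ be an invariant self-adjoint differential operator of order $d>0$ with positive principal symbol.

(a) As $t\to0^+$, $\ \operatorname{Tr}(e^{-tP}|M)\sim\sum_{j\ge0}b_j\,t^{(j-m)/d}$.

(b) If $m\ge1$, the number of eigenvalues of $P|_M$ that are at most $\tau$ satisfies
$$\mathcal N(\tau)=c\,\tau^{m/d}+O(\tau^{(m-1)/d}).$$
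For connected $G$, this also holds for classical pseudodifferential $P$.

Part (a) proves Richardson's conjecture on logarithms. It also proves his corresponding conjecture for Riemannian foliations, since he identifies the basic heat trace with such a trace for a weighted Laplacian [Ri, §2]. We do not claim the separate parity clause of those conjectures.

The remainder in (b) is optimal. For a closed subgroup of $O(r+1)$ acting on the round $S^r$, all eigenvalues have the form $l(l+r-1)$. This forces jumps of that order whenever $c>0$.

One question is left open: for nonabelian $G$ and singular $\alpha$, we do not identify the first nonzero coefficient of (1) geometrically in general.

**Method.** We show that the Hardy space of the sphere, the "basic example" of [GUW, §7], is a microlocal model for every torus action near every orbit. Traces then become sums over lattice points of polyhedra, and the Euler–Maclaurin formula applies whatever the singularities of the reduced space. Weyl's character formula passes from $T$ to $G$.

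## 2. Standard facts

A family is **negligible** if its kernel is $O(\hbar^\infty)$ in $C^\infty$. Its trace norm is then $O(\hbar^\infty)$. We write $\langle x\rangle=1+|x|$ and $\mathbb N=\{0,1,\dots\}$.

**(F1) Local structure** ([BG]; [GUW, §§2–5]). Microlocally near each point of $\Sigma$, we have $\Pi=RR^*$ and $R^*R=I$. Here $R$ is obtained, by composition with elliptic Fourier integral operators of order zero, from the model operator
$$R_0:\ e^{i\eta\cdot\theta}\mapsto(|\eta|/\pi)^{r/4}e^{-|\eta||y|^2/2}e^{i\eta\cdot\theta},\qquad \theta\in\mathbb T^n,\ y\in\mathbb R^r.$$
The map $A\mapsto R^*AR$ identifies Toeplitz operators microlocally with pseudodifferential operators in $n$ variables.

The full symbol of $R^*BR$ is an asymptotic sum of differential expressions in that of $B$, the $j$-th of which lowers homogeneity by $j$. Admissible families therefore have the usual semiclassical calculus on $\Sigma$: microsupports, products, commutators, microlocal inverses and Egorov's theorem. A family with zero principal symbol is $\hbar$ times an admissible family. Microlocal inverses of invariant operators, and partitions of unity subordinate to invariant covers, can be made invariant by averaging.

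**(F2) Toeplitz Fourier integral operators** ([B], [BG], [BLTW, §3.1]). Let $\kappa$ be a homogeneous symplectomorphism between open subcones of $\Sigma$ and $\Sigma'$, for two Toeplitz structures. The operators $F:\mathcal H\to\mathcal H'$ of order zero associated with $\kappa$ are microlocally of the form $R'F_0R^*$, where $F_0$ is an ordinary classical Fourier integral operator of order zero. This class does not depend on the choice of $R,R'$.

The principal symbol $\sigma_F$ is a section of a Hermitian line bundle, and operators elliptic at any given point exist. The operator $F^*F$ is Toeplitz with symbol $|\sigma_F|^2$. If $A$ is Toeplitz with symbol $a$, then $FAF^*$ is Toeplitz with symbol $(|\sigma_F|^2a)\circ\kappa^{-1}$. As in (F1), the same holds for admissible families.

**(F3) Functional calculus** (the symbol expansion of [T, Ch. XII, §1]). If $f\in C_c^\infty(\mathbb R)$ is constant near $0$, then $f(\hbar^dP)$ is a semiclassical pseudodifferential operator with full symbol $\sim f(p)+\sum_{j\ge1}\hbar^jb_j$. The $b_j$ are supported in $p^{-1}(\operatorname{supp}f')$.

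## 3. The sphere as a universal local model

Let $\mathcal H'$ be the Hardy space of $S^{2n-1}$, with its orthonormal basis of normalized monomials $e_\gamma$, $\gamma\in\mathbb N^n$. Its cone is $\Sigma'=\mathbb C^n\setminus0$, on which $r>0$ acts by $z\mapsto\sqrt r\,z$. The torus $\mathbb T^n$ acts on $e_\gamma$ with weight $\gamma$, and its moment map is
$$s(z)=(|z_1|^2,\dots,|z_n|^2).$$
Weights $w_1,\dots,w_n\in\Lambda$ define a homomorphism $T\to\mathbb T^n$. Put $Ws=\sum s_jw_j$. Then $e_\gamma$ has $T$-weight $W\gamma$, and the $T$-moment map is $W\circ s$.

The first lemma is a homogeneous version of the Marle–Guillemin–Sternberg normal form.

**Lemma 1.** Let $z\in\Sigma$. There are weights $w_1,\dots,w_n$, an integer $l\geq1$, and a $T$-equivariant homogeneous symplectomorphism $\kappa$ from an invariant conic neighbourhood $U$ of $z$ onto an open subset of $(\mathbb C^*)^l\times\mathbb C^{n-l}$, such that $\kappa(z)\in(\mathbb C^*)^l\times\{0\}$. It intertwines the $T$-moment maps.

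*Proof.* Let $K\subset T$ be the stabilizer of $z$, let $\mu$ be its $T$-moment, and let $Y$ be the radial vector field. With a sign fixed by convention, $\langle\mu,\xi\rangle=\pm\omega(Y,\xi_\Sigma)(z)$. This shows that the last assertion is automatic. It also shows that $\mu$ lies in the real span of the lattice $\Lambda_K$ of characters trivial on $K$. Let $l_0=\dim T/K$ be the rank of $\Lambda_K$.

Let $2l$ be the dimension of the symplectic space $(T_z\Sigma)^K$. It contains the isotropic space $\mathfrak t\cdot z$, so $l\ge l_0$. It also contains $Y(z)$, which is not in $\mathfrak t\cdot z$ because $q$ is invariant and $Yq>0$.

We choose generators $w_1,\dots,w_l$ of $\Lambda_K$ and numbers $s_j>0$ with $\sum_{j\le l}s_jw_j=\mu$.

- Suppose $\mu\ne0$. The dual lattice has a basis on which $\mu$ is positive: arrange $\mu(v_1)>0$, then add large multiples of $v_1$ to the other basis vectors. Take the dual basis as $w_1,\dots,w_{l_0}$, and put $w_j=0$ for $l_0<j\le l$.
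- Suppose $\mu=0$. Then $\mathfrak t\cdot z\oplus\mathbb RY$ is isotropic, so $l\ge l_0+1$. Take any basis of $\Lambda_K$, then minus its sum, then zeros. Take all $s_j=1$.

The symplectic complement of $(T_z\Sigma)^K$ is a sum of $n-l$ symplectic planes, each rotated by a nontrivial character of $K$. Characters of $K$ extend to $T$. So we can choose $w_{l+1},\dots,w_n$ such that $K$ acts in the same way on the last $n-l$ coordinate planes of $\mathbb C^n$.

The point $z'=(\sqrt{s_1},\dots,\sqrt{s_l},0,\dots,0)$ has stabilizer $K$ and moment $\mu$. Hence the map
$$\xi_\Sigma(z)\mapsto\xi_{\Sigma'}(z'),\qquad Y(z)\mapsto Y'(z')$$
is well defined, injective, and preserves the symplectic forms. By Witt's theorem it extends to a symplectic isomorphism of the $K$-fixed spaces. It then extends to a $K$-equivariant symplectic isomorphism $T_z\Sigma\to T_{z'}\Sigma'$.

The slice theorem for the proper action of $T\times\mathbb R_+$ gives an equivariant diffeomorphism $\kappa_0$ between neighbourhoods of the two orbits, with this differential at $z$. The forms $\omega$ and $\omega_1=\kappa_0^*\omega'$ agree at all points of the orbit $O=(T\times\mathbb R_+)z$. By homogeneity, $\omega_1-\omega=d\beta$ with $\beta=\iota_Y(\omega_1-\omega)$.

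Moser's vector field, defined near $O$ by $\iota_{v_t}((1-t)\omega+t\omega_1)=-\beta$, is invariant under $T\times\mathbb R_+$ and vanishes on $O$. Composing $\kappa_0$ with its time-one flow gives $\kappa$. ∎

The next lemma is a local form of the equivariant transfer in [BLTW, §3.1].

**Lemma 2.** After shrinking $U$, the following holds. Let $A_\hbar$ be $T$-invariant and admissible, with microsupport $Z\subset U$ and principal symbol $a$. Then there is an admissible $A'_\hbar$ on the sphere, with microsupport in $\kappa(Z)$ and principal symbol $a\circ\kappa^{-1}$, such that uniformly in $\lambda\in\Lambda$,
$$\operatorname{Tr}(A_\hbar|\mathcal H_\lambda)=\sum_{\gamma\in\mathbb N^n,\ W\gamma=\lambda}\langle A'_\hbar e_\gamma,e_\gamma\rangle+O(\hbar^\infty).\tag{2}$$

*Proof.* We construct an equivariant operator $F$ associated with $\kappa$ and elliptic at $z$. Start with any $F_1$ associated with $\kappa$, elliptic at $z$ and microsupported near its ray. The operators $tF_1t^{-1}$, $t\in T$, are all associated with $\kappa$. Their symbols at $z$ form a smooth function of $t$ that is nonzero at $t=1$, so it has a nonzero Fourier coefficient. The corresponding Fourier component $F_2$ is elliptic at $z$ and satisfies
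$$tF_2t^{-1}=\delta(t)F_2$$
for some character $\delta$ of $T$.

We claim that $\delta$ is trivial on the stabilizer $K$. Write $z=(x,\xi)$. A *packet at $z$* is a family
$$u_\tau=\tau^{\dim X/4}\,b\,e^{i\tau\psi}+o_{L^2}(1),\qquad\tau\to\infty,$$
where $b$ is smooth and supported near $x$, $b(x)\neq0$, $\psi(x)=0$, $d\psi(x)=\xi$, and $\operatorname{Im}\psi\ge c\operatorname{dist}(\cdot,x)^2$.

By stationary phase with complex phase, an ordinary elliptic Fourier integral operator of order zero maps packets to packets at the image point. So do $R_0$ and $R_0^*$, at points of the model cone. Indeed, on a packet of $\theta$-frequency $\tau\eta_0$, we may replace $|\eta|$ by $\tau|\eta_0|$ with error $o(1)$. Then $R_0$ is multiplication by a Gaussian in $y$, and $R_0^*$ is integration against it.

The inner product of two packets at the same point tends to a nonzero Gaussian integral. Thus $\langle F_2u_\tau,u'_\tau\rangle\ne0$ for large $\tau$, whenever $u_\tau$ and $u'_\tau$ are packets at $z$ and $\kappa(z)$. Averaging phases and amplitudes over $K$, we may take both packets $K$-invariant. This forces $\delta|_K=1$.

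Consequently $\delta^{-1}$ is the weight of a smooth nonvanishing function, homogeneous of degree zero, on a tube around the orbit of $z$. Cut this function off invariantly, quantize it, and take the Fourier component of that weight. We get a Toeplitz operator $S$ of order zero, elliptic at $z$, with $tSt^{-1}=\delta(t)^{-1}S$. Then $F=F_2S$ is equivariant.

Shrink $U$ so that $F^*F$ has an invariant microlocal inverse $B$ on $U$. Put $A'_\hbar=FA_\hbar BF^*$. Its symbol and microsupport are given by (F2). Since $A_\hbar-A_\hbar BF^*F$ is negligible, cyclicity of the trace gives (2). ∎

**Lemma 3.** Let $A'_\hbar$ be admissible on the sphere, with microsupport $Z'$. There are $a_j\in C_c^\infty(\mathbb R^n)$ such that, for all $J,L$ and all $\gamma\in\mathbb N^n$,
$$\langle A'_\hbar e_\gamma,e_\gamma\rangle=\sum_{j<J}\hbar^ja_j(\hbar\gamma)+O\big(\hbar^J\langle\hbar\gamma\rangle^{-L}\big).\tag{3}$$
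On $\mathbb R^n_{\ge0}$ the $a_j$ vanish outside $s(Z')$, and $a_0\circ s$ is the $\mathbb T^n$-average of the principal symbol.

The important point is that (3) is uniform up to the boundary of the orthant.

*Proof.* Let $De_\gamma=|\gamma|e_\gamma$, where $|\gamma|=\sum\gamma_i$. Use the coordinates $x=z/|z|$ and $r=|z|^2$ on $\Sigma'$, so that $r$ is the symbol of $D$. For $b\in C_c^\infty(\Sigma')$, the family $\Pi'b(x,\hbar D)\Pi'$ is admissible with symbol $b$. By (F1) and induction,
$$A'_\hbar=\sum_{j<J}\hbar^j\,\Pi'b_j(x,\hbar D)\Pi'+\hbar^JA_{\hbar,J},$$
with $b_j$ supported in $Z'$ and $A_{\hbar,J}$ admissible. The last term contributes an allowed remainder, because $A_{\hbar,J}(1+\hbar D)^L$ is uniformly bounded.

It remains to treat a single $b$. Its $\mathbb T^n$-average has the form $\bar b(s(x),r)$ with $\bar b$ smooth, by Whitney's theorem on even functions. Under the probability measure $|e_\gamma|^2dx$, the vector $u=s(x)$ has the Dirichlet distribution with parameters $\gamma_i+1$. The matrix entry is $\mathbb E\,\bar b(u,\hbar|\gamma|)$, and it vanishes unless $\hbar|\gamma|$ lies in a fixed compact subset of $(0,\infty)$.

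In terms of rising factorials, the moments are
$$\mathbb E\,u^\beta=\frac{\prod_i(\gamma_i+1)_{\beta_i}}{(|\gamma|+n)_{|\beta|}}.$$
In the relevant region these are smooth functions of $(\hbar\gamma,\hbar)$, up to $\hbar=0$. The mean $\bar u=\mathbb Eu$ satisfies $\bar u_i=(\gamma_i+1)/(|\gamma|+n)$.

We also have $\mathbb E|u-\bar u|^{2J}=O(|\gamma|^{-J})$. To see this, write $u_i=Y_i/S$, where $Y_i$ is a sum of $\gamma_i+1$ independent standard exponential variables, and $S=\sum Y_i$ is independent of $u$. Then $S(u_i-\bar u_i)=Y_i-\bar u_iS$ is a sum of $|\gamma|+n$ independent centred variables with uniformly bounded moments. Its $2J$-th moment is $O(|\gamma|^J)$, while $\mathbb ES^{2J}\ge|\gamma|^{2J}$.

Taylor expand $\bar b$ at $\bar u$ to order $2J-1$. Up to $O(\hbar^J)$, the matrix entry is then a smooth function of $(\hbar\gamma,\hbar)$. Taylor expansion in $\hbar$ gives (3). By uniqueness of asymptotic expansions, the coefficients on the orthant do not depend on $J$. They are differential expressions in $\bar b$ evaluated at $(s/\sum s_i,\sum s_i)$, and the first is $\bar b$ itself. This proves the remaining assertions. ∎

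## 4. Proof of Theorem 1

We need an Euler–Maclaurin formula with parameters. For dilates of a fixed polyhedron, see Berline–Vergne [BV].

Given finitely many cells in a lattice $\Gamma$, there is a finite partition of $\Gamma$ into cells such that each given cell is a union of its members. For a finite partition $\mathcal C$ into cells, let $S^m(\mathcal C)$ consist of the functions $u(x,\hbar)$ that have, on each cell, an expansion
$$u(x,\hbar)=\sum_{j<J}\hbar^{j-m}a_j(\hbar x)+O\big(\hbar^{J-m}\langle\hbar x\rangle^{-L}\big)\quad\text{for all }J,L,$$
with $a_j\in C_c^\infty(\Gamma\otimes\mathbb R)$.

**Lemma 4.** For every such partition $\mathcal C$ of $\Gamma\times\mathbb Z$, there is a partition $\mathcal C'$ of $\Gamma$ such that $u\mapsto\sum_{y\in\mathbb Z}u(x,y,\hbar)$ maps $S^m(\mathcal C)$ into $S^{m+1}(\mathcal C')$.

*Proof.* The remainders sum correctly, since $\sum_y\langle\hbar(x,y)\rangle^{-L-2}=O(\hbar^{-1}\langle\hbar x\rangle^{-L})$. So it suffices to sum $a(\hbar x,\hbar y)$ over the fibres of one cell.

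In that cell, $y$ lies in a progression $y_0+N\mathbb Z$. The inequalities involving $y$ have the form $by\ge\ell(x)$ or $by<\ell(x)$, where $b$ is a positive integer and $\ell$ is integral affine. The least element of the progression that is at least $\ell(x)/b$ is an affine function of $x$ on each coset of $bN\Gamma$.

Subdivide $\Gamma$ according to these cosets, the order of these affine functions, and the conditions not involving $y$. On each resulting cell the fibre is either always empty, or equal to
$$\{y\in y_0+N\mathbb Z:\ \ell_-(x)\le y<\ell_+(x)\}.$$
Here each of $\ell_-\le\ell_+$ is either infinite, or affine with values in the progression.

The one-dimensional Euler–Maclaurin formula gives, uniformly in $(\xi,\eta)$,
$$\sum_{i\ge0}a(\xi,\eta+iN\hbar)\sim\frac1{N\hbar}\int_\eta^\infty a(\xi,v)\,dv-\sum_{j\ge1}\frac{B_j}{j!}(N\hbar)^{j-1}\partial_\eta^{j-1}a(\xi,\eta),$$
where the $B_j$ are the Bernoulli numbers. Put $\xi=\hbar x$ and $\eta=\hbar\ell_\pm(x)$, and subtract. An infinite endpoint contributes no boundary terms.

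Finally, $\hbar\ell_\pm(x)$ is a linear function of $\hbar x$ plus a constant times $\hbar$, and we Taylor expand in the latter. All terms and remainders vanish unless $\hbar x$ lies in a fixed compact set. ∎

*Proof of Theorem 1.* Since $\Sigma/\mathbb R_+$ is compact, we can fix a finite cover of $\Sigma$ by sets $U$ as in Lemma 2. Up to a negligible family, $A_\hbar$ is a sum of $T$-invariant admissible families microsupported in these sets.

For each piece, consider the function on $\Lambda\times\mathbb Z^n$ equal to $\langle A'_\hbar e_\gamma,e_\gamma\rangle$ on the cell $\{\gamma\in\mathbb N^n,\ W\gamma=\lambda\}$ and to zero elsewhere. On this cell $|\lambda|=O(|\gamma|)$, so we may insert cutoffs in $\hbar\lambda$ into (3). The function therefore belongs to $S^0(\mathcal C)$, for a partition $\mathcal C$ depending only on $W$.

Apply Lemma 4 $n$ times and use (2). It follows that $\operatorname{Tr}(A_\hbar|\mathcal H_\lambda)$ belongs to $S^n(\mathcal C')$, for a partition $\mathcal C'$ of $\Lambda$ independent of $A_\hbar$.

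Let $\mathcal W$ be the Weyl group and $\rho$ the half-sum of the positive roots. For dominant $\lambda,\lambda'$, Weyl's character formula gives
$$\sum_{w\in\mathcal W}\operatorname{sgn}(w)\dim(V_{\lambda'})_{\lambda+\rho-w\rho}=\delta_{\lambda\lambda'}.$$
Since $A_\hbar$ is $G$-invariant and of trace class,
$$\operatorname{Tr}(A_\hbar|M_\lambda)=\sum_{w\in\mathcal W}\operatorname{sgn}(w)\operatorname{Tr}(A_\hbar|\mathcal H_{\lambda+\rho-w\rho}).$$
By Taylor's formula, a fixed translation of $\lambda$ preserves $S^n$, with the partition translated. Take a common refinement and intersect with $\Lambda_+$. ∎

**Uniformity in $f$.** For each $\hbar$ and $\lambda$, the map $f\mapsto\operatorname{Tr}(f(\hbar^dQ)|M_\lambda)$ is a distribution on $(0,\infty)$. Apply the Banach–Steinhaus theorem successively to the normalized remainders. It shows that the coefficients in (1) are distributions in $f$. It also shows that, for $f$ supported in a fixed compact set, each remainder constant is bounded by a $C^L$ norm of $f$. The same holds for fixed $\lambda$ and $0<\hbar\le1$.

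## 5. Proof of Theorem 2

Only finitely many stabilizers occur in $\Sigma$. At a point of $\Phi^{-1}(\alpha)$, the weight $\alpha$ vanishes on the Lie algebra of the stabilizer, so it has finite order on the stabilizer. Hence $N$ exists.

Split $A_\hbar$ into invariant pieces, each microsupported in a chart of Lemma 2. We can arrange that for each piece, either its microsupport misses $\Phi^{-1}(\alpha)$, or its chart is centred at a point $z\in\Phi^{-1}(\alpha)$. Put
$$\Delta=\{s\in\mathbb R^n_{\ge0}:Ws=\alpha\}.$$
By (2) and (3), the trace of a piece is asymptotic to
$$\sum_{j\geq0}k^{-j}\sum_{\gamma\in k\Delta\cap\mathbb Z^n}a_j(\gamma/k).\tag{4}$$
For pieces of the first kind, all $a_j$ vanish on $\Delta$. Consider a piece of the second kind.

*The period.* The character $N\alpha$ is trivial on the stabilizer of $z$, so $N\alpha=W\gamma_0$ for some $\gamma_0\in\mathbb Z^l\times\{0\}$. We may take the $a_j$ supported where $s_1,\dots,s_l>0$, and then drop the conditions $\gamma_1,\dots,\gamma_l\ge0$ from (4).

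For $k\equiv k_0\pmod N$, substitute $\gamma=\gamma'+(k-k_0)\gamma_0/N$. Then $\gamma'$ runs over the fixed cell
$$\{\gamma'\in\mathbb Z^l\times\mathbb N^{n-l}:W\gamma'=k_0\alpha\},$$
and with $\hbar=1/k$ we have $\gamma/k=\gamma_0/N+\hbar\gamma'-\hbar k_0\gamma_0/N$. Taylor's formula and Lemma 4 give an expansion in integer powers of $k$ whose coefficients depend only on $k_0$.

*The leading term of the sum.* Let $I$ be the set of indices $j$ such that $s_j$ is not identically zero on $\Delta$. The relative interior of $\Delta$ is $\Delta^\circ=\{s\in\Delta:s_j>0\text{ for all }j\in I\}$, and its affine hull is $\{s\in\mathbb R^I:Ws=\alpha\}$. Put
$$e=\dim\Delta,\qquad\Gamma=\mathbb Z^I\cap\ker W,\qquad K_I=\bigcap_{j\in I}\ker w_j\subset T.$$
The affine hull of $k\Delta$ contains a lattice point exactly when $k\alpha\in W\mathbb Z^I$. By duality, this means that $k\alpha$ is trivial on $K_I$. Let $\epsilon(k)$ be $1$ in that case and $0$ otherwise.

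When lattice points exist they form a coset of $\Gamma$. Comparing the Riemann sum with its integral, (4) equals
$$\epsilon(k)\,k^e\int_\Delta a_0\,ds+O(k^{e-1}),\tag{5}$$
where $ds$ is the Lebesgue measure for which $\Gamma$ has covolume one.

*Its geometric meaning.* The reduced space of the model is $s^{-1}(\Delta)/T$. Its part over $\Delta^\circ$ is open and dense, and the stabilizer there is $K_I$. This part is the product of $\Delta^\circ$ with the torus $\mathbb T^I/\operatorname{im}T$, whose character lattice is $\Gamma$. In these action-angle variables, Liouville measure is $(2\pi)^e\,ds$ times normalized Haar measure.

The same description applies over the relative interior of each proper face. So the rest of the reduced space is a finite union of manifolds of dimension less than $2e$.

Since $\kappa(U)$ meets the dense part, $e\le m$. If $e<m$, the chart does not meet $\Sigma_\alpha^{\rm top}$, and (5) is $O(k^{m-1})$. If $e=m$, the description of $a_0$ in Lemma 3 shows that (5) equals
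$$(k/2\pi)^m\int_{\Sigma_\alpha^{\rm top}}\epsilon_k\,a\,d\sigma+O(k^{m-1}),$$
where $a$ is the symbol of the piece. The integral converges absolutely. Summing over the pieces proves the theorem. ∎

## 6. Proof of Theorem 3

Modify $P$ on its finitely many nonpositive eigenvalues and take a $d$-th root. This reduces the theorem to $d=1$. Put $\hbar=1/k$ and restrict $k$ to one residue class modulo $N$, so that $\bar\mu=\bar\mu_k$ is fixed. All traces are taken on $M_{\lambda_k}$.

Let $E$ be noncritical. Let $\psi\ge0$ be smooth, equal to $1$ near $E$, and supported sufficiently close to $E$. Put $\sigma_k=k^{-m}\psi\mu_k$ and $h_0=\psi\bar\mu$. We shall show that $h_0$ has a smooth density and that
$$\sup_x\big|\sigma_k((-\infty,x])-h_0((-\infty,x])\big|=O(1/k).\tag{6}$$
This suffices: use (6) and its left limits near $E_1$ and $E_2$, and use (1) for the remaining smooth part of $1_{[E_1,E_2]}$.

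**Step 1: trace norm bounds.** An invariant admissible $A_\hbar$ has trace norm $O(k^m)$ on $M_{\lambda_k}$. Indeed, it equals $A_\hbar g(\hbar Q)$ up to a negligible family, for a suitable nonnegative $g\in C_c^\infty(0,\infty)$.

If its microsupport misses $\Phi^{-1}(G\alpha)$, the trace norm is $O(k^{-\infty})$. To see this, let $p_i$ be real homogeneous generators, of degrees $d_i$, of the invariant polynomials on $\mathfrak g^*$. The corresponding Casimir operators $D_i$ act on $V_{\lambda_k}$ by polynomials $\chi_i(k)=p_i(\alpha)k^{d_i}+\cdots$. The operator
$$\sum_i\hbar^{2d_i}(D_i-\chi_i(k))^2$$
vanishes on $M_{\lambda_k}$. Its semiclassical symbol $\sum_i(p_i\circ\Phi-p_i(\alpha))^2$ is nonzero off $\Phi^{-1}(G\alpha)$. So $A_\hbar$ is a left multiple of it, up to a negligible family.

**Step 2: decay of the Fourier transform.** Put
$$\hat\sigma_k(\zeta)=\int e^{i\zeta x}\,d\sigma_k(x)=k^{-m}\operatorname{Tr}\big(\psi(\hbar Q)e^{i\zeta\hbar Q}\big).$$
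We claim that for some $\varepsilon>0$ and all $J$,
$$|\hat\sigma_k(\zeta)|\le C_J\langle\zeta\rangle^{-J}\qquad(|\zeta|\le\varepsilon k).\tag{7}$$

Let $z\in\Phi^{-1}(G\alpha)\cap q^{-1}(E)$. The component $v$ of $H_q(z)$ normal to the orbit is nonzero and fixed by the stabilizer. By the slice theorem, the linear function $\langle v,\cdot\rangle$ on the slice gives an invariant $\theta\in C_c^\infty(\Sigma)$ with $H_q\theta(z)\ne0$.

By compactness, a partition of unity and Step 1, it is enough to estimate $\operatorname{Tr}(Ae^{itQ})$ when $A$ is invariant, admissible and microsupported in a compact invariant set $Z$ on which $H_q\theta\ne0$.

Let $\Theta$ be an invariant admissible family with symbol $\theta$. Then
$$[e^{itQ},\Theta]=t\,S(t)\,e^{itQ},\qquad S(t)=\int_0^1e^{iutQ}\,i[Q,\Theta]\,e^{-iutQ}\,du.$$
By Egorov's theorem, $S(t)$ is admissible and elliptic on $Z$, uniformly for $|t|\le\varepsilon$ if $\varepsilon$ is small.

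Suppose $A(t)$ is invariant, uniformly admissible and microsupported in $Z$. Then $A(t)=B(t)S(t)$ up to a negligible family, with $B(t)$ of the same kind. Hence
$$t\operatorname{Tr}\big(A(t)e^{itQ}\big)=\operatorname{Tr}\big(B(t)[e^{itQ},\Theta]\big)+O(\hbar^\infty)=\operatorname{Tr}\big([\Theta,B(t)]e^{itQ}\big)+O(\hbar^\infty).$$
The family $\hbar^{-1}[\Theta,B(t)]$ is again of the same kind. Iterating $J$ times and using Step 1 gives $|t/\hbar|^J\,|\operatorname{Tr}(Ae^{itQ})|=O(k^m)$. This proves (7).

**Step 3: removing the smoothing.** By (1) and its uniformity in $f$, there are a compactly supported distribution $h_1$ and an integer $L$ such that, for all real $\zeta$,
$$r_k(\zeta):=\hat\sigma_k(\zeta)-\hat h_0(\zeta)-k^{-1}\hat h_1(\zeta)=O\big(k^{-2}\langle\zeta\rangle^L\big).\tag{8}$$
Letting $k\to\infty$ in (7) shows that $\hat h_0$ decreases rapidly, so $h_0$ is smooth. For $k\ge|\zeta|/\varepsilon$, (7) and (8) then give
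$$|\hat h_1(\zeta)|\le C_J\big(k\langle\zeta\rangle^{-J}+k^{-1}\langle\zeta\rangle^L\big).$$
Taking $k$ comparable to $\langle\zeta\rangle^{J/2}$ shows that $\hat h_1$ also decreases rapidly.

Thus $r_k(\zeta)=O(\langle\zeta\rangle^{-J})$ for $|\zeta|\le\varepsilon k$. Take the geometric mean of this bound, with $J=L+4$, and (8). We obtain
$$|\hat\sigma_k(\zeta)-\hat h_0(\zeta)|\le Ck^{-1}\langle\zeta\rangle^{-2}\qquad(|\zeta|\le\varepsilon k).$$

Add to $h_0$ an $O(1/k)$ multiple of a fixed bump function, to get a density $g_k$ with the same mass as $\sigma_k$. The distributions $k(\sigma_k-g_k)$ are bounded, have mass zero, and have support in a fixed compact set. Hence also $|\hat\sigma_k(\zeta)-\hat g_k(\zeta)|\le C|\zeta|/k$ for $|\zeta|\le1$.

Esseen's inequality [Pe, Ch. V, §1], for a positive measure and a real density of equal mass, states that
$$\sup_x\Big|\sigma_k((-\infty,x])-\int_{-\infty}^xg_k\Big|\le C\int_{-\varepsilon k}^{\varepsilon k}\frac{|\hat\sigma_k-\hat g_k|}{|\zeta|}\,d\zeta+\frac{C\sup|g_k|}{\varepsilon k}.$$
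The right side is $O(1/k)$, which proves (6). ∎

## 7. Proof of Theorem 4

We use the known bound $\mathcal N(\tau)=O(\tau^{m/d})$. It holds for the Laplacian by [D, BH1], and then for $P$ by ellipticity and the min-max principle. If $P$ is differential, positivity of its symbol forces $d$ to be even. All traces below are on $M$.

**Reduction to connected groups.** Suppose $P$ is differential. Embed $G$ in $\tilde G=U(r)\times U(V)$, using a faithful representation and $V$. Then $V$ extends to an irreducible representation of $\tilde G$.

Let $\tilde X=\tilde G\times_GX$, and let $\Delta_{\tilde G}$ be a bi-invariant Laplacian. The operator $P+\Delta_{\tilde G}^{d/2}$ descends to an invariant self-adjoint differential operator on $\tilde X$ with positive symbol. By Frobenius reciprocity, $\operatorname{Hom}_{\tilde G}(V,L^2(\tilde X))=M$, and on this space the new operator is $P$ plus a constant. Adding a constant affects neither assertion. So assume $G$ is connected and $V=V_\nu$.

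**Test functions that need not vanish near zero.** Let $P$ be differential and put $n'=\dim X+1$. We claim that for $g\in C_c^\infty(-\tfrac12,\infty)$,
$$\operatorname{Tr}g(\hbar^dP)\sim\sum_{j\ge0}c_j(g)\,\hbar^{j-n'}.\tag{9}$$

We add a circle, following the device of Paul and Uribe recalled in [GUW, §4]. On $X\times S^1$ take $\Pi=I$, the group $G\times S^1$, and the elliptic operator $P+D_\theta^d$. The multiplicity space of the weight $(\nu,k)$ is $M$, and on it
$$k^{-d}(P+D_\theta^d)=1+k^{-d}P.$$
So (1) gives (9) along the sequence $\hbar=1/k$, $k\in N\mathbb N$. The $c_j$ are distributions on $(-1,\infty)$, and the expansion is uniform on bounded sets of test functions.

For $r$ near $1$, put $g_r(x)=g(r^dx)$. If $r$ is rational, compare the expansions for those $k$ with both $k$ and $k/r$ in $N\mathbb N$. This gives
$$c_j(g_r)=r^{j-n'}c_j(g).$$
By continuity, the identity holds for all $r$ near $1$. For arbitrary small $\hbar$, choose $k\in N\mathbb N$ nearest to $1/\hbar$ and put $r=\hbar k$. Then $g(\hbar^dP)=g_r(k^{-d}P)$, and (9) follows.

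**Proof of (a).** Fix $\varphi\in C_c^\infty(-\tfrac12,\tfrac12)$ equal to $1$ near $0$. Put $g(x)=\varphi(x)e^{-x}$, and define $f_l\in C_c^\infty(0,\infty)$ by
$$f_l(y)=\big(\varphi(2^{-d}y)-\varphi(y)\big)e^{-2^{dl}y}\qquad(y>0).$$
For small $t=\hbar^d$, a telescoping sum gives
$$e^{-tP}=g(\hbar^dP)+\sum_{l\ge0}f_l\big((2^{-l}\hbar)^dP\big).$$

Apply (9) to the first term. To the $l$-th summand apply Theorem 1, with fixed weight $\nu$ and parameter $2^{-l}\hbar$. The $f_l$ have a common compact support, and each of their $C^L$ norms is $O(2^{-Jl})$ for every $J$. By uniformity in $f$, both the coefficients and the remainders can be summed over $l$.

So the heat trace has a complete expansion in integer powers of $\hbar=t^{1/d}$. The bound on $\mathcal N$ shows that the trace is $O(\hbar^{-m})$, which proves (a).

**Proof of (b).** Now $G$ is connected and $P$ may be pseudodifferential. Use the constant ladder $\alpha=0$, $\lambda_k=\nu$. Every $E>0$ is noncritical. Indeed, on $\Phi^{-1}(0)$ the Liouville one-form annihilates the orbit directions, whereas its value on $H_p$ is $d\cdot p\neq0$ by Euler's identity.

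For large integers $k$,
$$\mathcal N(k^d)=\operatorname{Tr}\varphi(k^{-d}P)+\mu_k\big((1-\varphi)1_{(0,1]}\big).$$
By (6) at $E=1$ and by (1), whose coefficients are now constant, the second term is $c'k^m+O(k^{m-1})$.

For the first term, let $\Delta_X$ be the Laplacian of an invariant metric with the given volume density. By (F3), $\varphi(\hbar^dP)-\varphi(\hbar^2\Delta_X)$ is admissible. Theorem 1 for this difference, together with (9) for $\Delta_X$, shows that $\operatorname{Tr}\varphi(\hbar^dP)$ has an expansion in integer powers of $\hbar$. It is $O(\hbar^{-m})$, so at $\hbar=1/k$ it equals $c''k^m+O(k^{m-1})$.

Thus $\mathcal N(k^d)=ck^m+O(k^{m-1})$. Monotonicity of $\mathcal N$ gives (b) for all $\tau$. ∎
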